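\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{A uniform Tits alternative for CAT(0) cubical complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20F67, 20E08}
\keywords{CAT(0) cubical complex, Tits alternative, uniform exponential growth}

\begin{abstract}
Let $G$ act properly on a $d$-dimensional CAT(0) cubical complex, and
suppose its finite subgroups have order at most $q$. We show that every
subset of $G$ either generates a virtually abelian group, or has two words
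of length at most $N(d,q)$ which generate a free group of rank~$2$. The
bound is polynomial in $d$ and logarithmic in $q$, and both kinds of
dependence are necessary. For an arbitrary action of a finitely generated
group, either there is an invariant flat or two words of length at most
$28d^3$ generate a free semigroup. In particular, a finitely generated group
acting properly on a finite-dimensional CAT(0) cubical complex is virtually
abelian or has uniform exponential growth.
\end{abstract}

\maketitle

\section{Introduction}

For a subset $S$ of a group, let $B_S(r)$ be the set of products of at most
$r$ elements of $S\cup S^{-1}$. A group $G$ satisfies the {\em uniform Tits
alternative} if there is a number $N$ such that, for each $S\subset G$,
either $\langle S\rangle$ is virtually solvable or $B_S(N)$ contains a basis
of a rank~$2$ free group. This is a quantitative form of the dichotomy that
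Tits found for linear groups \cite{Tits}. It gives bounds on growth and on
non-amenability which do not depend on the choice of generators.

Sageev and Wise \cite{SW} proved that if a group with a bound on the orders
of its finite subgroups acts properly on a finite-dimensional CAT(0) cubical
complex, then each of its subgroups is virtually finitely generated abelian
or contains a rank~$2$ free group. We show that their alternative is
uniform under the same hypotheses.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $G$ act
properly on a CAT(0) cubical complex of dimension at most $d$, and suppose
that the finite subgroups of $G$ have order at most $q$. Put
$$N=Cd^5\bigl(d^2\log_2(2d)+\log_2q\bigr).$$
Then for each subset $S$ of $G$, either $B_S(N)$ contains a basis of a
rank~$2$ free group, or $\langle S\rangle$ is virtually a finitely generated
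abelian group.
\end{thm}

For a free action $q=1$, so $N$ depends only on the dimension. If one asks
only for a free semigroup, then no hypothesis on the action is needed. By a
{\em flat} we mean an isometrically embedded Euclidean space, possibly a
line or a point.

\begin{thm}\label{thm:semigroup}
Let $G$ be generated by a finite set $S$, and act on a CAT(0) cubical
complex of dimension at most $d$. Then either two elements of $B_S(28d^3)$
freely generate a free semigroup, or $G$ stabilizes a flat and acts on it
through a virtually abelian quotient.
\end{thm}

When the action is proper, the kernel of the action on the flat is finite.
A finitely generated finite-by-(virtually abelian) group is virtually
abelian, so we obtain uniform exponential growth, with no restriction on
torsion.

\begin{cor}\label{cor:growth}
Let $G$ be generated by a finite set $S$, and act properly on a CAT(0)
cubical complex of dimension at most $d$. If $G$ is not virtually abelian,
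then two elements of $B_S(28d^3)$ freely generate a free semigroup, and so
$$\lim_{r\to\infty}|B_S(r)|^{1/r}\ \geq\ 2^{1/(28d^3)}.$$
\end{cor}

The first step towards these results is an effective form of Sageev's
theorem on the existence of hyperbolic elements \cite[Thm~5.1]{Sageev95}.

\begin{thm}\label{thm:hyperbolic}
Let $G$ be generated by a finite set $S$, and act without a global fixed
point on a CAT(0) cubical complex of dimension at most $d$. Then $B_S(4d)$
contains a hyperbolic element.
\end{thm}

Three examples show how far the constants could be lowered.

{\em The constants in Theorems~\ref{thm:semigroup} and~\ref{thm:hyperbolic}
are at least $d+1$.} The group $(\Z/2*\Z/3)^d\rtimes\mathrm{Sym}(d)$ acts
properly on a product of $d$ trees and contains a rank~$2$ free group.
Generate it by a generator of $\Z/2$ in the first factor, a generator of
$\Z/3$ in the last factor, and the $d-1$ adjacent transpositions. Any $d$ of
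these $d+1$ elements generate a finite group, so $B_S(d)$ consists of
torsion elements.

{\em The logarithmic dependence on $q$ in Theorem~\ref{thm:main} is sharp,
even for trees.} Let $G$ be the HNN extension of
$(\Z/2)^m=\langle e_1,\dots,e_m\rangle$ with relations
$te_it^{-1}=e_{i+1}$ for $i<m$, and let $S=\{e_1,t\}$. Then $G$ acts
properly on a tree, is not virtually abelian, and has $q=2^m$. For
$u,v\in B_S(N)$, the commutator $[u,v]$ is a product of elements
$t^ie_1t^{-i}$, where $i$ ranges over at most $2N+1$ consecutive integers.
Hence $[u,v]^2=1$ if $2N+1\leq m$.

{\em The constant in Theorem~\ref{thm:main} grows like a power of $d$, even
for free actions.} Given $N\geq1$, let $p=(4N+1)^9$ and $Q=(\Z/p)^3$. Let
$G=\bigl(\prod_{y\in Q}F(a_y,b_y)\bigr)\rtimes\Z^3$, where $\Z^3$ translates
the indices. This group acts freely on the product of $\R^3$ with $p^3$
trees. Let $D$ be the image in $Q$ of $\{-N,\dots,N\}^3$. As $L$ ranges over
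the subgroups generated by two elements of $D$, the sets $D-D+L$ cover at
most $(2N+1)^6(4N+1)^3p^2<p^3$ points, so they all miss some $z\in Q$.
Generate $G$ by $a_0$, $b_z$ and the standard basis of $\Z^3$. For suitable
$L$, any two given elements of $B_S(N)$ lie in the subgroup generated by the
$a_y$ with $y\in D+L$, the $b_y$ with $y\in z+D+L$, and the preimage of $L$
in $\Z^3$. The two index sets are disjoint, so this subgroup is virtually
abelian. Thus length $N$ does not suffice in dimension $(4N+1)^{27}+3$.

The growth rate in Corollary~\ref{cor:growth} must also depend on $d$, by
the examples of Grigorchuk and de la Harpe \cite{GH}. In infinite dimensions
uniform exponential growth fails outright: Thompson's group $V$ acts
properly on a CAT(0) cubical complex, and Sauer and Schesler \cite{SS} have
shown that its exponential growth is not uniform.

Here are some earlier uniform results.

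\medskip
\noindent\underline{Uniformly short free subgroups} were found in:
\begin{enumerate}
\item linear groups \cite{BG}, with a bound depending only on the size of
the matrices \cite{Breuillard};
\item word-hyperbolic groups \cite{Koubi};
\item subgroups of mapping class groups \cite{Mangahas}.
\end{enumerate}
\noindent\underline{Uniform exponential growth} was proved, apart from
elementary cases, for:
\begin{enumerate}
\setcounter{enumi}{3}
\item amalgams and HNN extensions \cite{BdlH};
\item groups acting freely \cite{KS}, or properly \cite{GJN}, on CAT(0)
square complexes;
\item groups acting freely on a CAT(0) cubical complex which has isolated
flats and admits a geometric action \cite{GJN};
\item many virtually torsion-free hierarchically hyperbolic groups
\cite{ANS}.
\end{enumerate}

\medskip
Our closest predecessors are Kar and Sageev \cite{KS}, Jankiewicz
\cite{Jan}, and Gupta, Jankiewicz and Ng \cite{GJN}.
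Theorem~\ref{thm:semigroup} and Corollary~\ref{cor:growth} extend the
two-dimensional results of \cite{KS,GJN} to all dimensions. For two
generators and $d\leq3$, a version of Theorem~\ref{thm:hyperbolic} is proved
in \cite{GJN}, where higher dimensions are left open. In arbitrary
dimension, Jankiewicz showed that for two elements acting freely, either
there is a short free semigroup, or certain powers generate a virtually
abelian group, or certain conjugates of powers stabilize a hyperplane. As
far as we know, Theorem~\ref{thm:main} is new already for square complexes.

Several of our tools are borrowed. Ping-pong triples and the all-or-nothing
lemma come from \cite{KS}, and their use in higher dimensions, together with
Ramsey's theorem, from \cite{Jan}. Skewering, and ping-pong with flipped
halfspaces, are as in Caprace and Sageev \cite{CS}. Our signed counts of
halfspaces are modeled on the transfer characters in Caprace's appendix to
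\cite{CFI}. The main new points are Lemma~\ref{lem:shorten}, which shortens
skewering elements and so produces an invariant set of hyperplanes, and the
orbit count in Proposition~\ref{prop:count}, which takes the place of an
induction on dimension.

We have not found the optimal exponents of $d$, and the first of the
following questions remains unanswered here.

\begin{prob}
\begin{enumerate}
\item Can $28d^3$ be replaced by a linear function of $d$ in
Theorem~\ref{thm:semigroup}?
\item Does Theorem~\ref{thm:main} extend to free actions on median spaces
of finite rank?
\end{enumerate}
\end{prob}

\section{Preliminaries}

Throughout, $X$ is a CAT(0) cubical complex of dimension at most $d$, where
$d\geq1$, and $G$ acts on $X$ by automorphisms. The action is {\em proper}
if the stabilizers of cubes are finite. Until the last paragraph of the
paper, $G$ is generated by a finite set $S$. We write $|g|$ for word length
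and $B(r)$ for $B_S(r)$.

\subsection{Cubical complexes and halfspaces}

We regard a halfspace $h$ as a set of vertices, and write $h^*$ for its
complement. It {\em separates} two vertices if it contains exactly one of
them. Halfspaces $h,k$ are {\em nested} if one properly contains the other,
and {\em transverse} if each of $h,h^*$ meets each of $k,k^*$. We use the
following standard facts; see \cite{Sageev95,Sageev14}.

\begin{enumerate}
\item[(F1)] A family of pairwise transverse halfspaces has at most $d$
members, and they have a common vertex.
\item[(F2)] The combinatorial distance between two vertices is the number
of hyperplanes between them. If $y\neq x$, then some halfspace dual to an
edge at $x$ contains $y$ but not $x$.
\item[(F3)] A nonempty intersection of halfspaces spans a convex subcomplex
$Y$, which is a CAT(0) cubical complex. The halfspaces of $Y$ correspond
bijectively to the halfspaces of $X$ that separate two vertices of $Y$.
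\item[(F4)] There is a projection $\pi$ from the vertices of $X$ to those of
$Y$, commuting with automorphisms that preserve $Y$, such that a halfspace
containing $\pi(x)$ but not $x$ contains all the vertices of $Y$.
\end{enumerate}

After passing to the cubical subdivision, we assume that $gh\neq h^*$ for
all $g\in G$ and all $h$. Two distinct translates of a halfspace are then
transverse, nested or disjoint, or they have disjoint complements.

Call $h$ {\em narrow} if $h\cap uh=\emptyset$ for some $u\in B(2d-1)$. A
halfspace contained in a narrow one is narrow.

\begin{lem}\label{lem:translates}
(1) If $h$ has at least $m$ translates, then it has distinct translates
$u_0h,\dots,u_{m-1}h$ with $|u_i|\leq i$.

\noindent (2) Suppose that two distinct translates of $h$ are not
transverse. Then $uh\subsetneq h$ for some $u\in B(2d-1)$, or $h$ is narrow,
or $h^*$ is narrow.
\end{lem}

\begin{proof}
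The sets $B(i)h$ increase strictly until they fill the orbit, which gives
(1). For (2), apply (1) with $m=d+1$, or to the whole orbit if it is
smaller. Two of the resulting translates $u_ih,u_jh$ are not transverse.
Hence neither are $h$ and $u_i^{-1}u_jh$, and $|u_i^{-1}u_j|\leq2d-1$.
\end{proof}

\begin{lem}\label{lem:avoid}
Fix $r$, and let $\mathcal N$ be a family of halfspaces, each disjoint from
its translate by some element of $B(r)$. If $h^*\not\subset k$ for all
$h,k\in\mathcal N$, then some vertex lies in no member of $\mathcal N$.
\end{lem}

\begin{proof}
A member of $\mathcal N$ containing a vertex $x$ separates $x$ from a point
of the finite set $B(r)x$. So each vertex lies in finitely many members.
Choose $x$ for which this number is least. Suppose $x\in h\in\mathcal N$,
and let $x'$ be the projection of $x$ to $h^*$. A halfspace containing $x'$
but not $x$ contains $h^*$, and so is not in $\mathcal N$. Thus $x'$ lies in
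fewer members than $x$, a contradiction.
\end{proof}

\subsection{Skewering and types}

For $g\in G$, put
$$P(g)=\{h : g^nh\subsetneq h\text{ for some }n\geq1\}.$$
The hyperplanes bounding these halfspaces are the ones {\em skewered} by
$g$. We have $P(ugu^{-1})=uP(g)$, and $h\in P(g)$ if and only if
$h^*\in P(g^{-1})$. Let $\one_h$ be the indicator function of $h$.

\begin{lem}\label{lem:skewer}
Let $g\in G$ and let $x$ be a vertex.
\begin{enumerate}
\item If $h\in P(g)$, then $g^ix\in h$ and $g^{-i}x\notin h$ for all large
$i$. Hence $P(g)\cap P(g^{-1})=\emptyset$, and two distinct members of
$P(g)$ are transverse or nested.
\item If $h\in P(g)$, then $g^jh\subsetneq h$ for some $1\leq j\leq d$.
\item If $k\subset h\in P(g)$ and $k\notin P(g)$, then the halfspaces
$g^ik$ are distinct, and any two are transverse or disjoint.
\item If $h'\subset k\subset h$ with $h,h'\in P(g)$, then $k\in P(g)$.
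\item $\sum_{h\in P(g)}\bigl(\one_h(gx)-\one_h(x)\bigr)$ is the number of
$\langle g\rangle$-orbits in $P(g)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose $g^nh\subsetneq h$. By (F2), the strictly decreasing chain
$(g^{ni}h)_{i\in\Z}$ has empty intersection, and its union contains every
vertex. Apply this to $x,gx,\dots,g^{n-1}x$.

(2) By (1) and (F1), two of $h,gh,\dots,g^dh$ are nested, and
$g^jh\supsetneq h$ is impossible for $j>0$.

(3) Let $i>0$. By hypothesis $g^ik$ is not properly contained in $k$. If
$k\subset g^ik$, then $k\subset g^{im}h$ for every $m\geq0$, contrary to
(1). Finally $k^*$ meets $g^ik^*$, because $h^*$ meets $g^ih^*$.

(4) Otherwise two of the $g^ik$ are disjoint, by (3) and (F1). But they
contain members of $P(g)$, and these meet.

(5) The orbit of $h$ contributes
$\sum_{i\in\Z}\bigl(\one_h(g^{i+1}x)-\one_h(g^ix)\bigr)$, which is $1$ by
(1).
\end{proof}

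Let $T=T^{-1}$ be a subset of $G$. The {\em $T$-type} of a halfspace $h$ is
$$t(h)=\{g\in T: h\in P(g)\},$$
so that $t(h^*)=t(h)^{-1}$. A set $\HH$ of halfspaces is {\em $T$-coherent}
if it is closed under complements, its members have nonempty types, and
$t(h)\subset t(k)$ whenever $k\subset h$ are in $\HH$. For a type $t$ and
vertices $y,z$, we then put
$$\chi_t(y,z)=\sum_{h\in\HH,\ t(h)=t}\bigl(\one_h(z)-\one_h(y)\bigr).$$
Note that $\chi_t(x,y)+\chi_t(y,z)=\chi_t(x,z)$ and
$\chi_{t^{-1}}=-\chi_t$. Let $E(x)$ be the set of members of $\HH$ which are
dual to an edge at $x$ and do not contain $x$.

\begin{lem}\label{lem:types}
Let $\HH$ be $T$-coherent and let $x$ be a vertex.
\begin{enumerate}
\item The members of $\HH$ have at most $d$ types up to inversion.
\item $|E(x)|\leq2d$.
\end{enumerate}
Suppose also that $g\in T$, and that $\HH$ contains every halfspace
separating $x$ from $gx$.
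\begin{enumerate}
\setcounter{enumi}{2}
\item If $g$ stabilizes each member of $E(x)$, then $gx=x$.
\item If $\chi_t(x,gx)=0$ for every type $t$, then $P(g)=\emptyset$.
\end{enumerate}
\end{lem}

\begin{proof}
If $k\subset h$ are in $\HH$, then coherence applied to this inclusion and
to $h^*\subset k^*$ gives $t(h)=t(k)$. So members of $\HH$ whose types are
neither equal nor inverse are transverse, and (1) follows from (F1).

Two members of $E(x)$ are not nested, and their complements contain $x$. So
they are transverse, or else they are disjoint and have inverse types. No
nonempty type equals its inverse, by Lemma~\ref{lem:skewer}(1). Choosing one
type from each inverse pair therefore splits $E(x)$ into two pairwise
transverse families, which proves (2).

If $gx\neq x$, then by (F2) some $h\in E(x)$ contains $gx$. Since
$gx\notin gh$, we have $gh\neq h$, which proves (3). For (4), the sum in
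Lemma~\ref{lem:skewer}(5) equals $\sum_{t\ni g}\chi_t(x,gx)$.
\end{proof}

\subsection{Groups acting on CAT(0) spaces}

With its CAT(0) metric, $X$ is complete and quasi-isometric to its
$1$-skeleton. We need three results about this metric.

\begin{thm}\label{thm:cat0}
(1) Automorphisms of $X$ are semi-simple \cite{Bridson}, and so are their
restrictions to nonempty invariant closed convex subsets
\cite[II.6.2]{BH}.

\noindent (2) If a group of isometries of a complete CAT(0) space has a
finite orbit, then its fixed set is nonempty, closed and convex
\cite[II.2.8]{BH}.

\noindent (3) A finitely generated virtually abelian group acting properly
by semi-simple isometries on a complete CAT(0) space stabilizes a flat
\cite[II.7.2]{BH}.
\end{thm}

\section{The Main Theorem}

We find in turn a short hyperbolic element, a short free semigroup, and a
short free subgroup.

\subsection{Hyperbolic elements}

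An element $g$ with $gh\subsetneq h$ has unbounded orbits, and so is
hyperbolic. Theorem~\ref{thm:hyperbolic} is therefore the case of the
following proposition in which $\WW$ consists of all halfspaces.

\begin{prop}\label{prop:fix}
Let $\WW$ be a $G$-invariant set of halfspaces, closed under complements.
Suppose there are no $g\in B(4d)$ and $h\in\WW$ with $gh\subsetneq h$. Then
there is a nonempty $G$-invariant convex subcomplex $Y$, no two vertices of
which are separated by a member of $\WW$.
\end{prop}

\begin{proof}
We first show that for each $h\in\WW$, one of $\bigcap_g gh$ and
$\bigcap_g gh^*$ is nonempty. If the distinct translates of $h$ are pairwise
transverse, this is (F1). Otherwise Lemma~\ref{lem:translates}(2) shows that
for each $g\in G$, one of $gh$ and $gh^*$ is narrow. Observe that:
\begin{equation}\label{eq:sides}
\text{if $k\in\WW$ and $k\cap uk=\emptyset$ with $|u|\leq2d+1$, then $k^*$
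is not narrow.}
\end{equation}
Indeed, $k^*\cap vk^*=\emptyset$ with $|v|\leq2d-1$ would give
$uk\subsetneq k^*\subset vk$, where $|v^{-1}u|\leq4d$.

We may assume that $h^*$ is narrow. For $s\in S\cup S^{-1}$, the halfspace
$sh^*$ is disjoint from its translate by an element of $B(2d+1)$. By
\eqref{eq:sides}, $sh$ is not narrow, so $sh^*$ is. Inductively, every
$gh^*$ is narrow and no $gh$ is. In particular $gh\not\subset g'h^*$ for all
$g,g'$, and Lemma~\ref{lem:avoid} provides a vertex lying in every $gh$.

Now choose a vertex $x$ minimizing the number $\nu(x)$ of pairs
$(s,h)\in S\times\WW$ such that $h$ separates $x$ from $sx$. Suppose $(s,h)$
is such a pair. We have just found a $G$-invariant convex subcomplex whose
vertices all lie in $h$ or all lie in $h^*$. Let $\pi$ be the projection to
it. For any $s'\in S$, a halfspace separating $\pi(x)$ from
$s'\pi(x)=\pi(s'x)$ also separates $x$ from $s'x$, by (F4). Since $h$ does
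not separate $\pi(x)$ from $s\pi(x)$, we get $\nu(\pi(x))<\nu(x)$, which is
absurd.

Hence $\nu(x)=0$. As $\WW$ is invariant, none of its members separates two
points of $Gx$. Let $Y$ be spanned by the intersection of the members of
$\WW$ that contain $x$.
\end{proof}

\subsection{Free semigroups}

A {\em ping-pong triple of length at most $R$} consists of halfspaces
$h,uh,vh$, with $u,v\in B(R)$, such that $uh$ and $vh$ are disjoint subsets
of $h$. Then $u$ and $v$ freely generate a free semigroup. To prove
Theorem~\ref{thm:semigroup}, we may thus assume throughout this subsection
that
$$\text{there is no ping-pong triple of length at most }R=28d^3.$$

The next lemma is a form of the all-or-nothing lemma of
\cite[Lem~13]{KS} and \cite[Lem~2.3]{Jan}.

\begin{lem}\label{lem:all}
Suppose that $h\in P(a)$, that $uh\subset h$ or $uh\supset h$, and that
$d^2|a|+|u|\leq R$. Then $uh\in P(a)$.
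\end{lem}

\begin{proof}
Replacing $(h,a)$ by $(h^*,a^{-1})$ if necessary, assume $uh\subset h$.
Choose $1\leq j\leq d$ with $a^jh\subset h$. If $uh\notin P(a)$, then by
Lemma~\ref{lem:skewer}(3) and (F1), $uh$ is disjoint from $a^{ij}uh$ for some
$1\leq i\leq d$. Then $h,uh,a^{ij}uh$ is a ping-pong triple of length at
most $R$.
\end{proof}

\begin{lem}\label{lem:shorten}
If $h\in P(b)$ for some $b\in B(4d+2)$, then $h\in P(a)$ for some
$a\in B(4d)$.
\end{lem}

\begin{proof}
Suppose not. By Lemma~\ref{lem:skewer}(2) there is a positive power $c$ of
$b$ with $ch\subsetneq h$ and $|c|\leq6d^2$. Put $h_n=c^nh$. By
Lemma~\ref{lem:all} with $u=c^{\pm1}$, if $a\in B(4d)$ and $P(a)$ contains
one $h_n$, then it contains them all. Therefore:
\begin{equation}\label{eq:nonest}
\text{no $h_n$ is nested with its translate by an element of $B(4d)$.}
\end{equation}

By Lemma~\ref{lem:translates}(2), for each $n$ one of $h_n$ and $h_n^*$ is
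narrow. Fix a vertex $x$. A narrow halfspace cannot contain the finite set
$B(2d-1)x$. So $h_n$ is not narrow for $n\ll0$, and $h_n^*$ is not narrow
for $n\gg0$. Consequently $h_{n-1}^*$ and $h_n$ are both narrow for some
$n$. Put $k=h_n$. Since $k^*=ch_{n-1}^*$, there are elements $w,w'$ of length
at most $2|c|+2d\leq14d^2$ with
$$wk^*\subset k\qquad\text{and}\qquad w'k\subset k^*.$$

Choose distinct translates $k_i=u_ik$, for $0\leq i\leq2d$, with
$|u_i|\leq2d$. No two are nested, by \eqref{eq:nonest}. Let $\Gamma$ be the
graph with vertices $k_0,\dots,k_{2d}$, in which two vertices are adjacent
when they are not transverse. We claim that if $k_i$ and $k_j$ are adjacent,
and $k_i\in P(a)$ with $|a|\leq10d$, then $k_j\in P(a^{-1})$.

Suppose first that $k_i\cap k_j=\emptyset$. Then
$$k_i^*\ \supset\ k_j\ \supset\ u_jwk^*=(u_jwu_i^{-1})k_i^*.$$
Here $k_i^*\in P(a^{-1})$, and
$d^2|a|+|u_jwu_i^{-1}|\leq10d^3+18d^2\leq R$. So the right-hand halfspace is
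in $P(a^{-1})$ by Lemma~\ref{lem:all}, and $k_j\in P(a^{-1})$ by
Lemma~\ref{lem:skewer}(4). Otherwise $k_i^*\cap k_j^*=\emptyset$. Then
$k_i\supset k_j^*\supset(u_jw'u_i^{-1})k_i$, and the same argument gives
$k_j^*\in P(a)$. This proves the claim.

Each $k_i$ lies in $P(a)$ for $a=u_ibu_i^{-1}$, and $|a|\leq8d+2\leq10d$. By
the claim, the vertices along any path from $k_i$ lie alternately in the
disjoint sets $P(a)$ and $P(a^{-1})$. Hence $\Gamma$ is bipartite. It has
$2d+1$ vertices, so $d+1$ of them are pairwise transverse, contradicting
(F1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semigroup}]
The set $\bigcup_{a\in B(4d)}P(a)$ is closed under complements. Since
$sP(a)=P(sas^{-1})$, Lemma~\ref{lem:shorten} shows that it is $G$-invariant.
Apply Proposition~\ref{prop:fix} to the set $\WW$ of all other halfspaces,
and replace $X$ by the resulting subcomplex. Every halfspace now lies in one
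of the finitely many sets $P(a)$ with $a\in B(4d)$. By
Lemma~\ref{lem:skewer}(1), there is no infinite family of pairwise disjoint
halfspaces.

It follows that the set of all halfspaces is $G$-coherent. Indeed, types are
nonempty. If $k\subset h\in P(g)$ and $k\notin P(g)$, then
Lemma~\ref{lem:skewer}(3), (F1) and the infinite Ramsey theorem would give
infinitely many pairwise disjoint translates of $k$.

By Lemma~\ref{lem:types}(1) there are finitely many types, and $G$ permutes
them, since $t(uh)=u\,t(h)\,u^{-1}$. Let $G_0$ be the kernel of this
permutation action. For $g\in G_0$ we have $\chi_t(gy,gz)=\chi_t(y,z)$. So
$\chi_t(x,gx)$ does not depend on the vertex $x$, and defines a homomorphism
$G_0\to\Z$. Let $K$ be the intersection of the kernels of these
homomorphisms. They are permuted by $G$, so $K$ is normal in $G$, and
$G_0/K$ is free abelian of rank at most $d$.

By Lemma~\ref{lem:types}(4), $P(g)=\emptyset$ for $g\in K$. The
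$K$-translates of a halfspace are therefore not nested. They also have the
same nonempty type, so by Lemma~\ref{lem:skewer}(1) they are pairwise
transverse, and there are at most $d$ of them. By Lemma~\ref{lem:types}(2)
and (3), a finite index subgroup of $K$ fixes $x$. Hence the fixed set $F$
of $K$ is a nonempty complete CAT(0) space.

The virtually abelian group $G/K$ acts on $F$ by semi-simple isometries.
This action is proper: $|\chi_t(x,gx)|$ is at most the combinatorial
distance from $x$ to $gx$, so only finitely many elements of $G_0/K$ move a
given point of $F$ by less than a given amount. By
Theorem~\ref{thm:cat0}(3), $G/K$ stabilizes a flat in $F$.
\end{proof}

\subsection{Free subgroups}

We drop the assumption about ping-pong triples. Call a halfspace $h$ {\em
$r$-small} if $h,uh,vh$ are pairwise disjoint for some $u,v\in B(r)$. A
halfspace contained in an $r$-small one is $r$-small, and if $h$ is
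$r$-small then $gh$ is $(r+2|g|)$-small.

\begin{lem}\label{lem:free}
If $h$ and $h^*$ are both $r$-small, then $B(5r)$ contains a basis of a
rank~$2$ free group.
\end{lem}

\begin{proof}
Choose $u,v,w\in B(r)$ with $h,uh,vh$ pairwise disjoint and
$wh^*\subset h$. The set $U=uh\cup vh$ lies in $h^*$, so it is disjoint from
$wU$. The element $\alpha=vwu^{-1}$ maps $uh^*$ into $vh$, and $\alpha^{-1}$
maps $vh^*$ into $uh$. Thus every nonzero power of $\alpha$ maps the
complement of $U$ into $U$. The same holds for $\beta=w\alpha w^{-1}$ and
$wU$. By the ping-pong lemma, $\alpha$ and $\beta$ are free generators.
\end{proof}

Put $M=3d^2$. This is at least $\binom{d+2}{2}$, and hence at least the
Ramsey number $R(3,d+1)$.

\begin{lem}\label{lem:ramsey}
Suppose that neither $h$ nor $h^*$ is $r$-small. If $u_1h,\dots,u_Mh$ are
distinct and $|u_i^{-1}u_j|\leq r$ for all $i,j$, then two of them are
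nested.
\end{lem}

\begin{proof}
Suppose not. By (F1) and the choice of $M$, there are three of them no two
of which are transverse. Each pair among these three is disjoint or has
disjoint complements. The two cases cannot both occur, since
$k\cap k'=\emptyset$ and $k^*\cap(k'')^*=\emptyset$ imply $k'\subset k''$.
So either the three halfspaces or their complements are pairwise disjoint,
and $h$ or $h^*$ is $r$-small.
\end{proof}

The next proposition holds for arbitrary actions. It says that when short
free subgroups are absent, some orbit has polynomial size at the
corresponding scale.

\begin{prop}\label{prop:count}
Let $G$ be generated by $S=\{a,b\}$, and let $n\geq3d^2$ be an integer.
Suppose that $B(80d^2n)$ contains no basis of a rank~$2$ free group. Then
there is a vertex $x$ which has at most $(n+1)^{6d^2}$ images under the
positive words of length $n$ in $a$ and $b$.
\end{prop}

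\begin{proof}
Applying Proposition~\ref{prop:fix} to the halfspaces with finite orbit, and
passing to the resulting subcomplex, we may assume that every halfspace has
infinite orbit. Put $\rho=4nM=12d^2n$, and let $\HH$ be the set of
halfspaces $h$ such that neither $h$ nor $h^*$ is $\rho$-small.

\medskip
\noindent{\em The vertex.} Put $r=16d^2n$, so that $r\geq\rho+4n$. By
Lemma~\ref{lem:free}, the complement of an $r$-small halfspace is not
$r$-small, and so is not contained in an $r$-small halfspace. By
Lemma~\ref{lem:avoid}, some vertex $x$ lies in no $r$-small halfspace. For
$|g|\leq2n$, the vertex $gx$ then lies in no $\rho$-small halfspace. Hence:
\begin{equation}\label{eq:inH}
\text{every halfspace separating two points of $B(2n)x$ belongs to $\HH$.}
\end{equation}

\noindent{\em Coherence.} We check that $\HH$ is coherent both for
$T=B(2n)$ and for $T'=B(4n)$. If $h\in\HH$, then
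Lemmas~\ref{lem:translates}(1) and~\ref{lem:ramsey} show that $h$ is nested
with its translate by an element of $B(2M)\subset T$. So types are nonempty.
Let $k\subset h$ be in $\HH$, and suppose $h\in P(g)$ with $g\in T'$. If
$k\notin P(g)$, then by Lemma~\ref{lem:skewer}(3) the halfspaces
$k,gk,\dots,g^{M-1}k$ are distinct and no two are nested. This contradicts
Lemma~\ref{lem:ramsey}, as $M|g|\leq\rho$.

We write $\chi_t$ for the counts associated with $T$-types, and
$\chi'_{t'}$ for those associated with $T'$-types. The {\em profile} of a
positive word $w$ of length $n$ is the family of integers $\chi_t(x,wx)$,
where $t$ ranges over the $T$-types of members of $\HH$.

\medskip
\noindent{\em There are at most $(n+1)^{4d^2}$ profiles.} We have
$$\chi_t(x,wx)=\sum\chi_t(px,psx),$$
where the sum is over the $n$ nonempty prefixes $ps$ of $w$, with
$s\in\{a,b\}$. The halfspaces separating $px$ from $psx$ are the $pk$, where
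$k$ separates $x$ from $sx$. Both $k$ and $pk$ are in $\HH$, by
\eqref{eq:inH}. The $T$-type of $pk$ is
$$\{g\in T: k\in P(p^{-1}gp)\},$$
which is determined by $p$ and the $T'$-type of $k$, because
$p^{-1}Tp\subset T'$. Thus $\chi_t(px,psx)$ is the sum of the numbers
$\chi'_{t'}(x,sx)$ over some set of $T'$-types $t'$.

By Lemma~\ref{lem:types}(1) there are at most $4d$ pairs $(t',s)$. So
$\chi_t(x,wx)$ is a combination of at most $4d$ fixed integers, with
coefficients in $\{0,\dots,n\}$, and takes at most $(n+1)^{4d}$ values. As
$\chi_{t^{-1}}=-\chi_t$, the profile is determined by at most $d$ of its
entries, and the bound follows.

\medskip
\noindent{\em Each profile accounts for at most $M^{2d}$ vertices.} Let $A$
be the set of words with a given profile, and let $w,w'\in A$. The element
$w'w^{-1}\in T$ carries $wx$ to $w'x$, and $\chi_t(wx,w'x)=0$ for all $t$.
By \eqref{eq:inH} and Lemma~\ref{lem:types}(4), $P(w'w^{-1})$ is empty.
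Conjugating, $P(w^{-1}w')$ is empty too. So for $h\in\HH$, no two of the
halfspaces $wh$ with $w\in A$ are nested. By Lemma~\ref{lem:ramsey}, there
are fewer than $M$ distinct ones.

By Lemma~\ref{lem:types}(2), the tuple $(wh)_{h\in E(x)}$ therefore takes at
most $M^{2d}$ values as $w$ ranges over $A$. If $w$ and $w'$ give the same
tuple, then $w^{-1}w'$ stabilizes each member of $E(x)$, and so $wx=w'x$ by
\eqref{eq:inH} and Lemma~\ref{lem:types}(3).

\medskip
Since $M\leq n$, the total number of vertices $wx$ is at most
$(n+1)^{4d^2}M^{2d}\leq(n+1)^{6d^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume first that $S$ is finite and that $\langle S\rangle$ is not virtually
abelian. By Corollary~\ref{cor:growth}, there are $a,b\in B_S(28d^3)$ which
freely generate a free semigroup. Put
$$n_0=100d^2\log_2(2d)\qquad\text{and}\qquad
n=\lceil n_0+2\log_2q\rceil.$$
As $n_0+1\leq101d^3$, we have $12d^2\log_2(n_0+1)\leq n_0$. The function
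$y/\log_2(y+1)$ is increasing, so $6d^2\log_2(n+1)\leq n/2$. Also
$\log_2q<n/2$, and therefore
$$2^n>q\,(n+1)^{6d^2}.$$

The positive words of length $n$ in $a$ and $b$ represent $2^n$ distinct
elements, and vertex stabilizers have order at most $q$. So every vertex has
more than $(n+1)^{6d^2}$ images under these words. By
Proposition~\ref{prop:count}, two words of length at most $80d^2n$ in $a$
and $b$ form a basis of a free group. They lie in $B_S(2240d^5n)$, and
$2240d^5n\leq N$ if we take $C=250000$.

Finally, let $S$ be arbitrary, and suppose that $B_S(N)$ contains no basis
of a rank~$2$ free group. Then each finite subset of $S$ generates a
virtually abelian group, so $\langle S\rangle$ has no rank~$2$ free
subgroup. By the theorem of Sageev and Wise quoted in the introduction,
$\langle S\rangle$ is virtually a finitely generated abelian group.
\end{proof}

\end{document}
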